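\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathcal H}
\newcommand{\ff}{\mathcal F}
\DeclareMathOperator{\drift}{drift}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Mixing flows with nondegenerate saddles\\ on surfaces of genus $2$ and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A typical minimal area-preserving surface flow with nondegenerate saddles
is known not to be mixing, although there is a mixing example in genus $5$.
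We show that mixing flows of this kind exist in every genus $g\ge2$, and
that they are dense among the flows with nondegenerate saddles and a dense
orbit. The case of genus $2$ solves a problem of Chaika and Wright.
\end{abstract}

\section{Introduction}
Suppose $h_t$ is a smooth flow on a closed connected surface $S$ of genus
$g$ which preserves an area form $\Omega$. Equivalently, its vector field
$W$ is such that $i_W\Omega$ is closed. A fixed point is
\emph{nondegenerate} if the linear part of $W$ there is invertible. It is
then either a center, or a saddle with eigenvalues $\pm\lambda$. Let $\mu$
be the probability measure proportional to $\Omega$. The flow is
\emph{mixing} if $\mu(U\cap h_tU')\to\mu(U)\mu(U')$ as $t\to\infty$ for all
measurable $U,U'$.

Kochergin (\cite{Ko2}) found mixing flows in every genus $g\ge1$. His
examples have degenerate saddles, which slow nearby orbits so much that
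transverse segments are sheared along the flow. If all fixed points are
nondegenerate, mixing requires $g\ge2$. Indeed, a center is surrounded by
invariant discs, and flows on the torus without fixed points are not mixing
(\cite{Ko1}). Katok, Sinai and Stepin (\cite{KSS}) asked in 1975 whether
mixing is possible when $g\ge2$.

The difficulty is that orbits passing on opposite sides of a nondegenerate
saddle are sheared in opposite senses, and the two effects tend to cancel.
Scheglov (\cite{Sc}), for two isomorphic saddles in genus $2$, and Ulcigrai
(\cite{U}), in general, showed that almost every minimal flow with
nondegenerate saddles fails to be mixing. Saddle loops can destroy the
cancellation and give mixing on a minimal component (\cite{SK}), but that
component is only part of the surface.

Chaika and Wright (\cite{CW}) answered the question with an example in
genus $5$. They approximate their flow by nonminimal flows in which a minimal
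component sees only one side of a saddle. They point out that this
configuration also occurs in genus $3$ and $4$ but cannot occur in genus
$2$, and they pose the existence of a mixing flow in genus $2$ as an open
problem.

In this paper we solve that problem and settle the question in every genus.
\begin{theorem}\label{thm:main}
Let $g\ge2$ and let $\lambda_1,\dots,\lambda_{2g-2}$ be positive numbers,
with $\lambda_1\ne\lambda_2$ if $g=2$. The closed orientable surface of
genus $g$ carries a real-analytic area-preserving mixing flow without saddle
connections whose fixed points are $2g-2$ nondegenerate saddles with
eigenvalues $\pm\lambda_j$.
\end{theorem}
Such flows are exceptional in the sense of measure, but they are dense.
\begin{theorem}\label{thm:dense}
Let $g\ge2$. Any smooth $\Omega$-preserving flow on $S$ with nondegenerate
fixed points and a dense orbit is a limit, in the $C^\infty$ topology on
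vector fields, of $\Omega$-preserving mixing flows with nondegenerate fixed
points and no saddle connections. The eigenvalues can be kept unchanged,
except possibly when $g=2$ and the two saddles have the same eigenvalues.
\end{theorem}

Our surfaces are modelled on those of Cheung and Masur (\cite{CM}). They split a translation
surface into slit tori, produce a sequence of new splittings by Dehn twists,
and pass to the limiting direction. Their twists exchange a summable amount
of area, and the limit is not ergodic. We twist a large number of times
about annuli of fixed area. The limit is then ergodic, but at each scale an
orbit is still unevenly distributed among the pieces of the previous
splitting. The idea that uneven distribution can prevent the cancellation of
shear is due to Chaika and Wright. The new observation is that the two
boundary circles of a cylinder already supply the necessary asymmetry, even
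in genus $2$.

We do not decide whether a genus $2$ flow with $\lambda_1=\lambda_2$ can be
mixing. Nor do we compute the Hausdorff dimension of the mixing flows, which
is a second problem in \cite{CW}, although Corollary~\ref{cor:arc} shows it
is positive.

\section{Splittings in $\hh(1,\dots,1)$}\label{Splittings}
Let $\hh=\hh(1,\dots,1)$ be the moduli space of genus $g$ translation
surfaces $(X,\omega)$ with $2g-2$ numbered simple zeroes. We write $\Sigma$
for the set of zeroes and $r$ for the flat distance to $\Sigma$.

Our surfaces are connected sums of rectangular tori
$T_j=\C/(a_j\Z+ib_j\Z)$, $0\le j\le g-1$. In the rectangle
$(0,a_0)\times(0,b_0)$ choose points
$$P_1,\dots,P_{g-1},Q_1,\dots,Q_{g-1}$$
such that both coordinates increase strictly along this list, the segments
$P_jQ_j$ are disjoint, and $w_j=Q_j-P_j$ lies in $(0,a_j)\times(0,b_j)$. For
example, take $P_j=(2j,j)$, $w_j=(3g,3g)$ and large tori. For each $j\ge1$
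slit $T_0$ along $P_jQ_j$, slit $T_j$ along a segment with holonomy $w_j$,
and glue the banks crosswise. The result has simple zeroes at the points
$P_j,Q_j$. Let $\ff$ be the family of these surfaces. Following \cite{CM},
we call the decomposition into slit tori, or any affine image of it, a
\emph{splitting}.

A horizontal line in $T_0$ which meets the $j$th slit goes once around $T_j$
and then resumes its course. So the horizontal direction is periodic, and
each boundary circle of a cylinder contains only one zero. The circle may
pass through that zero twice, and we call each passage a \emph{corner}.
Regard a cylinder $C$ as an edge of a directed graph $\Gamma$, running from
the zero on its lower side to the zero on its upper side. The edges and their
circumferences $\ell(C)$ are as follows.
$$\begin{array}{l|l|c|c}
\text{edge}&\ell(C)&\text{lower corners}&\text{upper corners}\\ \hline
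P_j\to P_{j+1}& a_0+a_1+\dots+a_j&2&1\\
P_{g-1}\to Q_1& a_0+a_1+\dots+a_{g-1}&2&2\\
Q_j\to Q_{j+1}& a_0+a_{j+1}+\dots+a_{g-1}&1&2\\
Q_{g-1}\to P_1& a_0&1&1\\
Q_j\to P_j& a_j&1&1
\end{array}$$
Here $1\le j\le g-2$ in the first and third rows and $1\le j\le g-1$ in the
last. No two of the linear forms $\ell(C)$ are proportional. The vertical
cylinders, crossed from left to right, are described by the same table with
$b_j$ in place of $a_j$. We call the lower (or left) side of a cylinder its
\emph{entrance} and the other side its \emph{exit}.

Suppose each zero $P$ is given a \emph{weight} $c(P)>0$. Let $c^-(C)$ and
$c^+(C)$ be the sums of the weights over the corners on the entrance and on
the exit of $C$. If a segment $\sigma$ moves upward through the horizontal
cylinders $C_0,C_1,\dots,C_m$ and $C_m=C_0$, then $C_1,\dots,C_m$ is a closed
path in $\Gamma$, and we set
\begin{equation}\label{eq:drift}
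 \drift(\sigma)=\sum_{i=1}^m\frac{c^-(C_i)-c^+(C_i)}{\ell(C_i)}.
\end{equation}
The drift across the vertical cylinders is defined in the same way.

Weights arise from area forms. Let $(X,\omega)\in\hh$ be arbitrary and let
$\Omega$ be a smooth positive area form on the Riemann surface $X$. In flat
coordinates $\Omega=\rho\,dx\wedge dy$. For a direction $\theta$, let $W$ be
$\rho^{-1}$ times the unit vector field in that direction. Near a zero $P$
choose a holomorphic coordinate $\zeta$ with $\omega=\zeta\,d\zeta$, and let
$V(\zeta)$ be the density of $\Omega$ in this coordinate. Then
$r=|\zeta|^2/2$, $\rho=V/2r$, and $W$ is given by
$\dot\zeta=e^{i\theta}\bar\zeta/V(\zeta)$. So $W$ is smooth on $X$, is
analytic if $\Omega$ is, and preserves $\Omega$. It has a nondegenerate
saddle at $P$ with eigenvalues $\pm1/V(0)$. We define $c(P)=V(0)$ and call
the flow $h_t$ of $W$ the \emph{flow of $\Omega$ in direction $\theta$}.

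We write $f\lesssim f'$ for $f=O(f')$, and $f\asymp f'$ if also
$f'\lesssim f$. Constants may depend on $(X,\omega,\Omega)$. Derivatives and
lengths refer to the flat metric. Near $P$ we have
\begin{equation}\label{eq:local}
 \Bigl|\nabla^j\Bigl(\rho-\frac{c(P)}{2r}\Bigr)\Bigr|\lesssim r^{-1/2-j},
 \qquad j=0,1,2.
\end{equation}
Since $\Delta(1/r)=r^{-3}$ there, it follows that on $X\setminus\Sigma$
\begin{equation}\label{eq:global}
 \rho\asymp 1/r,\qquad |\nabla^j\rho|\lesssim\rho^{j+1},\qquad
 \Delta\rho\ge\eps_0\rho^3-O(1)
\end{equation}
for some $\eps_0>0$.

For an oriented straight segment $\sigma$ in $X\setminus\Sigma$, with unit
normal $\nu$ pointing to its right, put
$$D(\sigma)=\int_\sigma\partial_\nu\rho,\qquad
  E(\sigma)=\Bigl(\int_\sigma\rho^3\Bigr)^{1/2},\qquad
  M(\sigma)=\max_\sigma\rho .$$
The flow takes time $\int_\sigma\rho$ to traverse $\sigma$, so $D(\sigma)$
measures the shear. Let $\sigma_t(p)$ be the orbit segment from $p$ to
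$h_tp$. Let $s_t(p)$ be its length, and let $D_t(p),E_t(p),M_t(p)$ be the
above quantities for this segment. Mixing will be deduced from the following
criterion.
\begin{theorem}\label{thm:criterion}
If $h_t$ is ergodic and $(|D_t|+E_t)/M_t\to\infty$ in measure as
$t\to\infty$, then $h_t$ is mixing.
\end{theorem}

The plan is to use a direction which is very well approximated by the
cylinder directions of a sequence of splittings. While an orbit winds inside
one cylinder, $E_t/M_t$ is large. When it crosses several cylinders and
returns to the first, $D_t/M_t$ is roughly its drift times a large logarithm.
In genus $2$, for instance, a vertical closed geodesic contained in $T_j$ has
drift
$$\bigl(c(P_1)-c(Q_1)\bigr)\Bigl(\frac{2}{a_0+a_1}-\frac1{a_j}\Bigr),$$
which is nonzero when the weights differ and $a_0\ne a_1$.

Theorem~\ref{thm:criterion} is proved in Section~\ref{Shear}. In
Section~\ref{Twists} we construct the sequence of splittings and compute the
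shear. In Section~\ref{Unbalanced} we find a dense set of surfaces on which
the relevant drifts do not vanish, and prove the main theorems.

\section{Shear and Mixing}\label{Shear}
In this section we rotate so that the flow is vertical, and assume $t\ge1$.
By (\ref{eq:global}) the function $1/\rho$ is Lipschitz and $W\log\rho$ is
bounded, so that
\begin{equation}\label{eq:slow}
 \rho(h_up)\le e^{O(|u|)}\rho(p).
\end{equation}
We have $s_t\lesssim t$ and
\begin{equation}\label{eq:time}
 D_t(p)=\int_0^t\frac{\rho_x}{\rho}(h_up)\,du,\qquad
 E_t(p)^2=\int_0^t\rho^2(h_up)\,du .
\end{equation}
Thus $D_t$ and $E_t$ are smooth on $X\setminus\Sigma$, and
$M_t+\sqrt t\lesssim E_t$.

The first lemma says that when $E_t/M_t$ is large, the convexity of the
travel time keeps the shear away from zero.
\begin{lemma}\label{lem:convex}
Given $N\ge1$ and $\eps>0$ there is an $R$ such that for all $t\ge1$ the set
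$$B=\{|D_t|\le NE_t\}\cap\{E_t\ge R(M_t+\sqrt t)\}$$
satisfies $\mu(B)<\eps$.
\end{lemma}
\begin{proof}
Fix $L\ge1$ and take $R$ large in terms of $N$ and $L$. Let $p\in B$ and
write $E=E_t(p)$, $M=M_t(p)$. For $|a|\le L/E$ let $\sigma^a$ be the
horizontal translate of $\sigma_t(p)$ by $a$, and $p^a$ its initial point.
Since $|a|\le L/RM$ and $1/\rho$ is Lipschitz, the translation avoids
$\Sigma$ and changes $\rho$ by a factor of at most $2$.

Put $\tau(a)=\int_{\sigma^a}\rho$. Then $\tau(0)=t$,
$\tau'(a)=D(\sigma^a)$, and
$$\tau''(a)=\int_{\sigma^a}\Delta\rho-\int_{\sigma^a}\rho_{yy}\asymp E^2 .$$
Here we used (\ref{eq:global}): the last integral is a boundary term of size
$O(M^2)$, and $t+M^2\le E^2/R^2$. Hence $|\tau(a)-t|\le NL+O(L^2)$.

So $\sigma_t(p^a)$ is obtained from $\sigma^a$ by adding or removing a final
orbit arc whose duration is bounded in terms of $N$ and $L$. By
(\ref{eq:slow}) and (\ref{eq:time}) this arc contributes $O_{N,L}(M)$ to $D$
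and $O_{N,L}(M^2)$ to $E^2$. For large $R$ we get
$$|D_t(p^a)-\tau'(a)|\le E,\qquad E_t(p^a)\le3E .$$
If $p^a\in B$, then $|\tau'(a)-\tau'(0)|\le(4N+1)E$, which forces
$|a|\lesssim N/E$.

Thus each point of $B$ is the center of a horizontal interval, of radius at
most $1$, in which $B$ has density $O(N/L)$. The intersection of $B$ with a
horizontal unit segment in $X\setminus\Sigma$ is compact. Cover it by such
intervals with multiplicity at most $2$. This shows that its length is
$O(N/L)$. Since the horizontal linear flow preserves flat area, the flat area
of $B$ is $O(N/L)$. As $\mu$ is absolutely continuous, it suffices to take
$L$ large.
\end{proof}

The passage from shear to mixing goes back to Kochergin (\cite{Ko2}). We
carry it out by an integration by parts against coboundaries, in the spirit
of \cite{FU} and \cite{FFK}.
\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Since $\int\rho^2\,d\mu=\infty$, the ergodic theorem gives
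$E_t^2/t\to\infty$ almost everywhere. Fix $N,\eps$ and let $R$ be given by
Lemma~\ref{lem:convex}. Outside a set of measure $\eps+o(1)$, the inequality
$|D_t|\le NE_t$ implies $E_t\le2RM_t$, and so $|D_t|+E_t\le2R(N+1)M_t$. By
hypothesis this last inequality holds on a set of measure $o(1)$. Therefore
\begin{equation}\label{eq:stretch}
 |D_t|/E_t\to\infty\quad\text{in measure.}
\end{equation}

Differentiating the identity $\int_{\sigma_t(p)}\rho=t$ in the horizontal
direction gives $\partial_xs_t=-D_t/(\rho\circ h_t)$. Hence for
$G\in C_c^\infty(X\setminus\Sigma)$
\begin{equation}\label{eq:commute}
 \partial_x(G\circ h_t)=G_x\circ h_t-D_t\cdot(WG)\circ h_t .
\end{equation}
The same formula and (\ref{eq:global}) give
$$|\partial_xD_t|\lesssim E_t^2+M_t|D_t|,\qquad
  |\partial_x(E_t^2)|\lesssim M_tE_t^2+M_t^2|D_t| .$$
Put $\psi_t=D_t/(D_t^2+E_t^2)$. Since $M_t+\sqrt t\lesssim E_t$, we obtain
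$$|\psi_t|\lesssim t^{-1/2},\qquad
  |\partial_x\psi_t|\le\frac{|\partial_xD_t|+|\partial_xE_t|}{D_t^2+E_t^2}
  \lesssim\frac{E_t}{E_t+|D_t|}.$$
By (\ref{eq:stretch}), the functions $\psi_t$, $\partial_x\psi_t$ and
$1-D_t\psi_t$ are uniformly bounded and tend to $0$ in measure.

For $f\in C_c^\infty(X\setminus\Sigma)$, multiply (\ref{eq:commute}) by
$f\psi_t\rho$ and integrate by parts:
$$\int fD_t\psi_t\,(WG)\circ h_t\;\Omega
  =\int f\psi_t\,G_x\circ h_t\;\Omega
  +\int\partial_x(f\rho\psi_t)\,G\circ h_t\,dx\,dy .$$
The right side tends to $0$, and so $\int f\cdot(WG)\circ h_t\,d\mu\to0$.

Finally, suppose $F\in L^2(\mu)$ is orthogonal to every $WG$. The space
$C_c^\infty(X\setminus\Sigma)$ is invariant under the flow, so
$\int F\cdot G\circ h_t\,d\mu$ is independent of $t$ for each $G$. Thus $F$
is invariant, hence constant. The functions $WG$ are therefore dense among
the functions of mean zero, and the flow is mixing.
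\end{proof}

\section{Building Shear by Twists}\label{Twists}
Let $X_0\in\ff$ be \emph{rational}, meaning that all its parameters have
rational coordinates. Let $(X,\omega)=A\cdot X_0$ with $A\in\GL_2^+(\R)$,
and let $\Omega$ be a smooth area form on $X$ with weights $c$. Let
$v_0,v_1$ be the columns of $A$ and $J=v_0\times v_1$ its determinant.

Choose an integer $n_*\ge2$ whose product with the modulus (width over
circumference) of each horizontal and each vertical cylinder of $X_0$ is an
integer. For $n\in n_*\Z$, the linear map which fixes $v_0$ and sends $v_1$
to $v_1+nv_0$ is the derivative of an affine automorphism of $X$. This
automorphism is a product of Dehn twists about the cylinders in direction
$v_0$, and it fixes each zero. The same holds with $v_0$ and $v_1$
interchanged. In genus $2$ the new slits are obtained by twisting the old
ones about the annulus which crosses them, and this is the operation of
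\cite[Section~3]{CM}.

Given positive multiples $n_1,n_2,\dots$ of $n_*$, define
$$v_{k+1}=v_{k-1}+n_kv_k,\qquad q_k=|v_k| .$$
Composing the twists alternately, we get for each $k$ an affine automorphism
fixing the zeroes whose derivative sends $(v_0,v_1)$ to $(v_k,v_{k+1})$ if
$k$ is even, and to $(v_{k+1},v_k)$ if $k$ is odd. It carries the original
splitting to the $k$th splitting. The cylinders in direction $v_k$ will be
called the cylinders of \emph{level} $k$. They are the images of the
horizontal or vertical cylinders of $X_0$, according to the parity of $k$.
From these they inherit their entrances, exits and the numbers
$\ell(C),c^\pm(C)$. So the drift across level $k$ is defined by
(\ref{eq:drift}).

The directions of the $v_k$ converge to a direction $\theta$, whose slope in
the basis $v_0,v_1$ is the irrational number $[n_1;n_2,n_3,\dots]$. Since
$X_0$ is tiled by squares, there is no saddle connection in direction
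$\theta$, and the linear flow is uniquely ergodic by the Veech dichotomy
(\cite{V2}, \cite{GJ}). The flow $h_t$ of $\Omega$ in direction $\theta$ has
the same orbits and an equivalent invariant measure, so it is ergodic.

From now on we assume $n_k\ge q_k$ for all large $k$. Implied constants may
depend on $A$ but not on the sequence $(n_k)$, and estimates are asserted for
$k$ sufficiently large. We have $q_{k+1}\asymp n_kq_k$. In particular
$\log q_k$ grows faster than any power of $k$.

A cylinder $C$ of level $k$ has circumference $\ell(C)q_k$ and width
$\asymp1/q_k$, and the saddle connections on its boundary have length
$\asymp q_k$. Let $e$ be the unit vector in direction $\theta$ or in
direction $v_{k+1}$. It is a multiple of $v_{k+1}+\xi v_k$ with
$0\le\xi\le1$, so its angle $\alpha$ with $v_k$ satisfies
\begin{equation}\label{eq:angle}
 \frac1{q_k\sin\alpha}=\frac1{|e\times v_k|}=\frac{q_{k+1}+O(q_k)}{J}.
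\end{equation}
A line in direction $e$ therefore passes from the entrance of $C$ to the exit
in length $\asymp q_{k+1}$, making $\asymp n_k$ turns on the way.

Let $\gamma_C$ be the central closed geodesic of $C$, oriented by $v_k$, and
let
$$\beta(C)=D(\gamma_C)/|\gamma_C|$$
be its shear per unit length. The following is our main estimate.
\begin{lemma}\label{lem:cross}
For cylinders of level $k$ we have $\beta(C)=O(\log q_k)$. Let $\sigma$ be a
segment in $X\setminus\Sigma$ in direction $\theta$ or $v_{k+1}$ which
crosses $m\ge0$ boundaries of level $k$. Suppose that its endpoints lie in
the same cylinder of level $k$, at distance at least $1/(2kq_k)$ from the
boundary. Then
\begin{align*}
 D(\sigma)={}&\frac{(-1)^k}{J}\drift(\sigma)\,q_{k+1}\log n_k
   +\sum_C\beta(C)\,|\sigma\cap C|\\
   &+O\bigl((m+1)(kq_{k+1}+M(\sigma))\bigr),
\end{align*}
where the drift and the sum refer to level $k$.
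\end{lemma}
\begin{proof}
Let $r_k=\eps_1/q_k$, where the constant $\eps_1$ is so small that $2r_k$ is
less than the width of every cylinder of level $k$. The set $\{r<r_k\}$ meets
each cylinder in disjoint half-discs, one at each corner. Fix a smooth
function $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Write
$\rho$ as the sum of a near part $\chi(r/r_k)\rho$ and a far part. We compute
their contributions to $D$ separately.

Let $F$ be the gradient of the far part. By (\ref{eq:global}),
$\int_X|F|\lesssim\log q_k$ and $\int_X|\nabla F|\lesssim q_k$. On a cylinder
$C$ use flat coordinates, with $x$ across the cylinder and $y$ along it.
Integrating along cross sections gives
\begin{align*}
 \int\sup_{x,x'}|F(x,y)-F(x',y)|\,dy&\le\int_C|\nabla F|\lesssim q_k,\\
 \int\sup_x|F(x,y)|\,dy&\lesssim q_k\int_C|F|+\int_C|\nabla F|
   \lesssim q_k\log q_k .
\end{align*}
The near part vanishes in a neighborhood of $\gamma_C$, so the second bound
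gives $\beta(C)=O(\log q_k)$.

By these bounds, an arc of $\sigma$ which makes exactly one turn in $C$
contributes $D(\gamma_C)+O(q_k+\alpha q_k\log q_k)$. This is $\beta(C)$ times
the length of the arc, up to an error $O(q_k)$. An incomplete turn
contributes $O(q_k\log q_k)$. Each of the $m+1$ visits of $\sigma$ to a
cylinder consists of $O(n_k)$ turns, so the far part contributes
$$\sum_C\beta(C)\,|\sigma\cap C|+O((m+1)q_{k+1}).$$

We turn to the near part. A straight arc in one of the discs, at distance at
least $\delta$ from the center, contributes $O(\int r^{-2})=O(1/\delta)$.
Slide each endpoint of $\sigma$ along the line of $\sigma$, within its
cylinder, until it lies on the central geodesic. The arcs added or removed
meet $O(n_k)$ half-discs and stay $1/(2kq_k)$ away from the boundary. So the
contribution changes by $O(kq_{k+1})$, and $M(\sigma)$ by $O(kq_k)$. If $m=0$
we are done. Otherwise $\sigma$ now consists of $m$ arcs from a central
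geodesic to an exit and $m$ arcs from an entrance to a central geodesic.

Consider first a complete chord of the disc about $P$, passing at signed
distance $x$ from $P$, where $x>0$ if $P$ is on its right. We have
$$\int_{-\infty}^\infty\frac{x\,dy}{2(x^2+y^2)^{3/2}}=\frac1x .$$
Cutting off $1/2r$ changes this integral by $O(1/r_k)$. Thus by
(\ref{eq:local}) the chord contributes
\begin{equation}\label{eq:chord}
 c(P)/x+O(q_k+|x|^{-1/2}).
\end{equation}

Now take an arc from the entrance of $C$ to $\gamma_C$, and lift it to the
strip covering $C$. At most one lifted corner is within $r_k$ of the point of
entry, and it contributes $O(M(\sigma))$. The half-discs further behind the
point of entry are missed. Those further ahead are met in complete chords,
for as long as the distance from the corner to the line is less than $r_k$.

For the lifts of a fixed corner these distances form an arithmetic
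progression $x_j=x_0+jd$, where $d=\ell(C)q_k\sin\alpha$ and
$1/M(\sigma)\lesssim x_0\le2d$. By (\ref{eq:angle}) we have
$r_k/d\asymp n_k$ and
\begin{align*}
 \sum_{x_j<r_k}\frac1{x_j}
  &=\frac1d\log\frac{r_k}d+O\Bigl(\frac1d+M(\sigma)\Bigr)\\
  &=\frac{q_{k+1}\log n_k}{J\ell(C)}+O(q_{k+1}+M(\sigma)).
\end{align*}
The errors in (\ref{eq:chord}) also add up to $O(q_{k+1}+M(\sigma))$. Since
$v_k\times v_{k+1}=(-1)^kJ$, these corners lie to the right of $\sigma$ for
even $k$ and to the left for odd $k$. So the arc contributes
$$\frac{(-1)^k}J\,\frac{c^-(C)}{\ell(C)}\,q_{k+1}\log n_k
   +O(q_{k+1}+M(\sigma)).$$
For an arc from $\gamma_C$ to the exit the corners lie on the other side, and
the same formula holds with $-c^+(C)$ in place of $c^-(C)$. The first and
last arcs of $\sigma$ lie in the same cylinder, so the coefficients add up to
$\drift(\sigma)$.
\end{proof}

\section{Unbalanced Splittings}\label{Unbalanced}
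To make use of Lemma~\ref{lem:cross} we need a splitting for which its first
term does not vanish.
\begin{definition}\label{def:unbalanced}
A surface in $\ff$ is \emph{unbalanced} for the weights $c$ if the following
conditions hold, and also hold with horizontal and vertical interchanged.
\begin{enumerate}
\item[(a)] Every positively oriented arc of a vertical core curve $\gamma_C$
which leaves a horizontal cylinder and ends in that same cylinder has nonzero
drift. The arc may wind around $\gamma_C$ any number of times.
\item[(b)] The numbers $\drift(\gamma_C)/\ell(C)$, for $C$ a vertical
cylinder, are distinct.
\end{enumerate}
\end{definition}
The drift of an arc in (a) is $j\drift(\gamma_C)+\delta$, where $j\ge0$
counts the complete turns and $\delta$ is zero or the drift of one of
finitely many closed paths in $\Gamma$. So (a) implies that such an arc
$\sigma$, if it crosses $m$ boundaries, satisfies
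\begin{equation}\label{eq:linear}
 |\drift(\sigma)|\gtrsim m .
\end{equation}
The paths in $\Gamma$ followed by the core curves are locally constant on
$\ff$, and when $\drift(\gamma_C)\ne0$ only boundedly many $j$ can give zero
drift nearby. Hence being unbalanced is an open condition.

\begin{lemma}\label{lem:generic}
Suppose that $c(P_{g-1})\ne c(Q_1)$, or that $g\ge3$ and all weights are
equal. Then the rational unbalanced surfaces are dense in $\ff$.
\end{lemma}
\begin{proof}
We claim that every nonempty closed path in $\Gamma$ contains an edge with
$c^-\ne c^+$. All edges other than $P_{g-1}\to Q_1$ move forward in the list
$Q_1,\dots,Q_{g-1},P_1,\dots,P_{g-1}$. So the path contains
$P_{g-1}\to Q_1$, which proves the claim in the first case. In the second
case, the path reaches $P_{g-1}$ either by $P_{g-2}\to P_{g-1}$ or by
$Q_{g-2}\to Q_{g-1}\to P_{g-1}$. Either way it uses a cylinder with two
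corners on one side and one on the other.

The reciprocals of pairwise nonproportional linear forms are linearly
independent, since their poles are distinct. By the claim, the drift of each
nonempty closed path is therefore a nonzero rational function of the $a_j$.
In (b) the numerators are such functions, while the denominators are pairwise
nonproportional linear forms in the $b_j$. So no two of the ratios agree
identically. The same applies with the two directions interchanged. Thus all
surfaces outside countably many hypersurfaces in $\ff$ are unbalanced. The
lemma follows because the condition is open.
\end{proof}

We use the following result to leave the family $\ff$.
\begin{theorem}\label{thm:emm}{\bf\cite[Theorem~2.2]{EMM}}
A closed $\GL_2^+(\R)$-invariant subset of a stratum is a finite union of
affine invariant submanifolds. In particular, in period coordinates it is
locally a finite union of complex linear subspaces.
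\end{theorem}

\begin{corollary}\label{cor:dense}
Fix weights $c$ for the numbered zeroes, distinct if $g=2$. The surfaces
$A\cdot X_0$, where $A\in\GL_2^+(\R)$ and $X_0$ is rational and unbalanced
for $c$, are dense in $\hh$.
\end{corollary}
\begin{proof}
Number the points $P_j,Q_j$ so that Lemma~\ref{lem:generic} applies. The
closure $Z$ of the set in question is invariant and contains $\ff$. The
numbers $a_j$ and $ib_j$, together with the positions in $T_0$ of the other
zeroes relative to $P_1$, are period coordinates. In these coordinates $\ff$
is open in $\R^g\times(i\R)^g\times\C^{2g-3}$, which spans $\C^{4g-3}$ over
$\C$. By Theorem~\ref{thm:emm} the image of $Z$ in the stratum with
unnumbered zeroes has interior. Since the covering is finite, so does $Z$.

That stratum is connected (\cite{KZ}). So is $\hh$, because the local
deformations of a zero of order $2g-2$ realise every permutation of the
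simple zeroes. The action of $\SL_2(\R)$ on the unit area surfaces of $\hh$
is ergodic for a measure of full support (\cite{M}, \cite{V1}). Hence
$Z=\hh$.
\end{proof}

The main theorems will follow from this corollary and the next proposition,
in which we keep the notation of Section~\ref{Twists}.
\begin{proposition}\label{prop:key}
Let $X_0$ be rational and unbalanced for $c$, and let $\Omega$ be any smooth
area form on $A\cdot X_0$ with weights $c$. There is a $K\ge1$ such that if
$n_k\ge q_k^K$ for all large $k$, then the flow of $\Omega$ in the limiting
direction $\theta$ is mixing.
\end{proposition}
\begin{proof}
We first show that different cylinders of the same level shear at very
different rates. Let $C$ have level $k$. Apply Lemma~\ref{lem:cross} at level
$k-1$ to $\gamma_C$, started at a point on a central geodesic of level $k-1$.
Here $m=O(1)$ and $M(\gamma_C)=O(q_k)$. Dividing by the length $\ell(C)q_k$,
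we find
$$\beta(C)=\frac{(-1)^{k-1}}J\,\frac{\drift(\gamma_C)}{\ell(C)}\log n_{k-1}
   +O(\log q_{k-1}).$$
Now $\log n_{k-1}\ge K\log q_{k-1}$ and $\log n_{k-1}\asymp\log q_k$. If $K$
is large, condition (b) gives
\begin{equation}\label{eq:rates}
 |\beta(C)-\beta(C')|\gtrsim\log q_k
 \quad\text{for $C\ne C'$ of level $k$.}
\end{equation}

Given a large $t$, define $k$ by
$$k^3q_k\le t<(k+1)^3q_{k+1}.$$
Let $Y_k$ be the set of points at distance at least $1/(kq_k)$ from the
boundary of their cylinder of level $k$. Its complement has flat area
$O(1/k)$. By ergodicity, $s_u/u$ converges almost everywhere to
$\kappa=\int\rho^{-1}d\mu>0$. So if $\delta_k\to0$ slowly enough, the set
$$Z_k=\{p:\ |s_u(p)/u-\kappa|\le\delta_k\text{ for all }u\ge k\}$$
has measure tending to $1$. Let $G_t$ be the set of $p$ such that
$$p,\,h_tp\in Y_k\cap Z_k,\qquad p\in Y_{k+1},\qquad
  M_t(p)\le k^4q_{k+1}.$$
If the last condition fails, the straight line from $p$ comes within
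$O(1/(k^4q_{k+1}))$ of $\Sigma$ in length $O(t)$. Such points have flat area
$O(1/k)$. Since $\mu$ is invariant and absolutely continuous,
$\mu(G_t)\to1$.

By Theorem~\ref{thm:criterion} it suffices to show that $(|D_t|+E_t)/M_t$ is
large on all of $G_t$ except a set of measure $o(1)$. There are three cases,
according to the behavior of $\sigma=\sigma_t(p)$ at level $k$.

Case 1: $\sigma$ stays in one cylinder. Then it stays in $Y_k$, since its
endpoints lie there, and so $M_t\lesssim kq_k$. As $p\in Z_k$, the segment
makes $\gtrsim k^3$ turns. On each turn it passes within $O(1/q_k)$ of a
corner, which adds $\gtrsim q_k^2$ to $E_t^2$. Hence
$E_t/M_t\gtrsim\sqrt k$.

Case 2: $\sigma$ crosses $m\ge1$ boundaries and ends in the cylinder where it
began. By (\ref{eq:angle}) at level $k+1$, its displacement perpendicular to
$v_{k+1}$ is $O(k^3/q_{k+2})$. Since $p\in Y_{k+1}$, the segment stays in one
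cylinder of level $k+1$. It therefore visits the same sequence of level $k$
cylinders as an arc of the core curve of that cylinder, and
(\ref{eq:linear}) gives $|\drift(\sigma)|\gtrsim m$.

The first term in Lemma~\ref{lem:cross} thus has size
$\gtrsim Kmq_{k+1}\log q_k$. Since $|\sigma|\lesssim mq_{k+1}$ and
$k^4=o(\log q_k)$, the other terms are $O(mq_{k+1}\log q_k)$. If $K$ is large
we obtain $|D_t|/M_t\gtrsim k^{-4}\log q_k$, which tends to infinity.

Case 3: $p$ and $h_tp$ lie in different cylinders $C$ and $C'$. Let $B$ be
the set of such $p\in G_t$ with $|D_t(p)|\le k^5q_{k+1}$. For the other
points in this case $|D_t|/M_t\ge k$, so it is enough to prove
$\mu(B)\le1/k$.

Let $p\in B$, put $U=q_{k+1}/k^3$, and let $u=jU$ with $1\le j\le k$. By
(\ref{eq:angle}), the segments $\sigma_u(p)$ and $\sigma_u(h_tp)$ move a
distance $O(1/(k^2q_k))$ across their cylinders. So Lemma~\ref{lem:cross}
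applies to both, with $m=0$ and $M\lesssim kq_k$. Using (\ref{eq:time}) and
$p,h_tp\in Z_k$, we get
\begin{align*}
 D_t(h_up)-D_t(p)&=D_u(h_tp)-D_u(p)\\
  &=\kappa u\bigl(\beta(C')-\beta(C)\bigr)
     +O(\delta_ku\log q_k+kq_{k+1}).
\end{align*}
By (\ref{eq:rates}) this has size $\gtrsim k^{-3}q_{k+1}\log q_k$, which
exceeds $2k^5q_{k+1}$. Hence $h_up\notin B$. It follows that the sets
$h_{jU}B$, $0\le j\le k$, are pairwise disjoint, and $\mu(B)\le1/k$.
\end{proof}

\begin{corollary}\label{cor:arc}
For $(X,\omega)=A\cdot X_0$ and $\Omega$ as in Proposition~\ref{prop:key},
every open arc of directions contains a set of positive Hausdorff dimension
for which the flow of $\Omega$ is mixing and has no saddle connections.
\end{corollary}
\begin{proof}
Since $X_0$ is tiled by squares, the derivatives of its affine automorphisms
which fix each zero contain a subgroup of finite index in $\SL_2(\Z)$
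(\cite{GJ}). Multiplying $A$ on the right by an element of this subgroup does
not change $(X,\omega)$, so we may assume that $v_1$ points into the given
arc. Let $K$ be given by Proposition~\ref{prop:key} for this choice of $A$.

Take $b>K+1$ and let each $n_k$ range over the multiples of $n_*$ between
$\exp(b^k)$ and $2\exp(b^k)$. This gives a tree of splittings, and along each
branch $\log q_k\sim b^k/(b-1)$. So every limiting direction is mixing. If
$b$ is large, then so is $n_1$, and these directions lie in the arc.

Their slopes form a Cantor set of continued fractions. Each interval of stage
$k-1$ contains $m_k\asymp\exp(b^k)$ intervals of stage $k$. Since $n_*\ge2$,
these are separated by gaps of size at least $g_k$, where
$-\log g_k\sim2b^{k+1}/(b-1)$. By \cite[Example~4.6]{Fa} the dimension is at
least
\[\liminf_{k\to\infty}\frac{\log(m_1\cdots m_{k-1})}{-\log(m_kg_k)}
  =\frac1{b+1}.\qedhere\]
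\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give the zeroes the weights $1/\lambda_j$, arranged so that
Lemma~\ref{lem:generic} applies, and let $X_0$ be rational and unbalanced.
Multiply the hyperbolic area form of $X_0$ by $e^f$, where $f$ is a
real-analytic function whose values on $\Sigma$ are chosen to produce these
weights. The flows of the resulting area form are real-analytic and have the
required saddles. By Corollary~\ref{cor:arc}, uncountably many of them are
mixing and have no saddle connections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $\eta=-i_W\Omega$. This is a closed form with nondegenerate zeroes. If
$\eta(p)\ne0$, the dense orbit crosses a short transversal through $p$ on
both sides of $p$. Joining two such crossings along the orbit and tilting
slightly, we obtain a closed curve through $p$ on which $\eta$ is positive.
By Calabi's theorem (\cite{Ca}), a closed form with nondegenerate zeroes and
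this property is harmonic for some smooth Riemannian metric. In the conformal
structure $X$ of that metric $\eta=\re\omega$, where $\omega$ is holomorphic
with simple zeroes. The given flow is then the vertical flow of $\Omega$ on
$(X,\omega)\in\hh$. Let $c$ be its weights.

If $g=2$ and the weights are equal, choose pairs of distinct weights
$c_j\to c$. Otherwise put $c_j=c$. By Corollary~\ref{cor:dense} there are
surfaces $(X_j,\omega_j)\to(X,\omega)$, each an affine image of a rational
surface which is unbalanced for $c_j$. Using a smooth local trivialisation of
the family of Riemann surfaces over Teichm\"uller space, we may regard the
$\omega_j$ as forms on $S$ which converge to $\omega$ in $C^\infty$.

The weights of $\Omega$ at the zeroes of $\omega_j$ converge to $c$. Pull
$(X_j,\omega_j)$ back by a diffeomorphism which is a dilation near each zero.
We can choose these diffeomorphisms to tend to the identity in $C^\infty$ and
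to make the weights exactly $c_j$.

By Corollary~\ref{cor:arc} there are directions $\theta_j\to\pi/2$ in which
the flow of $\Omega$ on $(X_j,\omega_j)$ is mixing and has no saddle
connections. Its saddles have eigenvalues $\pm1/c_j(P)$, and its vector field
$W_j$ satisfies
$$-i_{W_j}\Omega=\re\bigl(e^{i(\pi/2-\theta_j)}\omega_j\bigr)\longrightarrow\eta$$
in $C^\infty$. Hence $W_j\to W$, as required.
\end{proof}

\end{document}
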